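\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{MT}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Hh}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\Large On the Optimal Rate of Convergence to SLE$_6$\\ for Critical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For critical site percolation on the triangular lattice at scale $1/n$ in a smooth domain, we show that the driving function of the exploration path can be coupled with that of SLE$_6$ to within $n^{-\psi_*+o(1)}$, where $\psi_*=23-6\sqrt{14}=0.5500\ldots$, and that no coupling achieves a larger exponent. Over arbitrary simply connected domains the best exponent is $1/2$.
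\end{abstract}

\section{Introduction}

Smirnov's proof of Cardy's formula \cite{Sm} implies that the exploration path of critical site percolation on the triangular lattice converges to SLE$_6$; see \cite{CN}. Schramm \cite{Sch} asked for the speed of convergence in theorems of this kind. For loop--erased random walk, Bene\v s, Johansson Viklund and Kozdron \cite{BJK} coupled the driving function with Brownian motion to within $n^{-1/24+o(1)}$. For percolation, a power law for crossing probabilities was found by Binder, Chayes and Lei \cite{BCL} in general domains, and by Mendelson, Nachmias and Watson \cite{MNW}, with explicit exponents, in piecewise analytic ones. A stated motivation of \cite{BCL} was a rate for the interface itself. Binder and Richards \cite{BR}, building on \cite{JV}, later showed that the interface converges at \emph{some} power rate, and this is a main input to the sharp arm asymptotics of \cite{DGLZ}. To our knowledge, the true exponent has not been identified for any lattice model converging to SLE. Here we identify it for the driving function of percolation.

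The answer has a geometric explanation. An edge has length $1/n$, but Loewner's equation sees its size after uniformization, and this is largest when the edge sits at the end of a thin spike. The thinnest spikes of SLE$_6$ are described by an endpoint of its tip multifractal spectrum \cite{JVL}, and on them an edge has conformal size about $n^{-\psi_*}$. While the path runs along one edge its driving function is smooth, so it cannot follow a Brownian motion more closely than this. We prove that there is no other obstruction.

The established route from an observable to a driving function \cite{LSW,BJK,BR} loses powers of $n$ in two places, and both losses must be removed. First, the error in Cardy's formula has to be controlled in the fractal domains cut out by the path. We show that it is at most the conformal size of a hexagon, to the power $1-o(1)$. Second, Skorokhod embedding gives away a square root. We supplement it with a strong approximation theorem of Koml\'os--Major--Tusn\'ady type \cite{KMT}, for martingales whose conditional variance is known only approximately. The resulting coupling looks into the future of the path. It is accurate enough to transfer derivative estimates from SLE$_6$ back to the lattice, which in turn controls the conformal size of the hexagons.

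Our results concern the driving function. We do not determine the optimal rate for the traces in the Euclidean metric.

\section{Preliminaries}

\subsection{The Model Under Consideration}

We tile the plane with regular hexagons of side $\delta=n^{-1}$ and color them blue or yellow by fair coin tosses. A \emph{lattice domain} is a Jordan domain whose closure is a finite union of hexagons. Marked boundary points are never placed at reflex corners, and a hexagon touches an arc if they share a segment. With four marked points, there is then either a yellow crossing between one pair of opposite arcs or a blue crossing between the other pair, and not both.

Take a circuit of hexagons in which only consecutive ones are adjacent, and let $\Omega_n$ consist of the circuit and what it encloses. Split the circuit into a blue path and a yellow path, and color the enclosed hexagons at random. The \emph{exploration path} $\gamma$ is the interface joining the two points $a_n,b_n\in\partial\Omega_n$ where the colors meet, with blue on its left. Let $\phi_n:\Hh\to\Omega_n$ be conformal, with $\phi_n(0)=a_n$ and $\phi_n(\infty)=b_n$. We always assume that $\dist(\phi_n(i),\partial\Omega_n)$ is bounded below. The curve $\phi_n^{-1}(\gamma)$ is described by Loewner's equation
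\[
\partial_tg_t(z)=\frac{2}{g_t(z)-W(t)},\qquad g_0(z)=z,
\]
and $W=W_n$ is its \emph{driving function}. The driving function of SLE$_6$ is $U=\sqrt6\,B$, with $B$ a standard Brownian motion.

We speak of the \emph{smooth case} if $\partial\Omega_n$ stays within $O(1/n)$ of the boundary of a fixed $C^2$ Jordan domain $\Omega$. The Green function of $\Omega_n$ then lies between those of an inner and an outer parallel domain of $\Omega$. With Koebe's theorem this gives, for some $C$,
\begin{equation}\label{smooth}
|\phi_n'(z)|\asymp(1+|z|)^{-2}\qquad\text{whenever}\qquad \im z\ge C\delta\,(1+|z|)^2 .
\end{equation}

\begin{nota}
We write $X\lesssim Y$ if $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. The constants $C,c>0$ may change from line to line. They may depend on fixed parameters, such as exponents and the time horizon, but not on $n$.
\end{nota}

\subsection{The Observable}\label{obs}

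Consider a lattice domain with marked points $u_1,u_2,u_3$ in counterclockwise order. Let $\partial_j$ be the arc opposite $u_j$, with indices modulo $3$, and let $\tau=e^{2\pi i/3}$. We use the following known facts.

\begin{itemize}
\item[$\circ$] For a vertex $v$ of the tiling, let $E_j(v)$ be the event that a simple yellow path from $\partial_{j+1}$ to $\partial_{j-1}$ separates $v$ from $\partial_j$. Smirnov's observable is $S(v)=\sum_j\tau^j\,\Pp(E_j(v))$. The events $E_j(v)$ are determined by the yellow crossing closest to $\partial_j$. Each hexagon of this extremal crossing touches $\partial_j$ or is adjacent to a blue path that does.

\item[$\circ$] Let $v$ be an interior vertex and $v'$ its neighbor in the unit direction $e$. The event $E_j(v')\setminus E_j(v)$ requires three disjoint monochromatic arms, not all of one color, from the hexagons at $v$ to the three arcs. Its probability is unchanged when $(j,e)$ is replaced by $(j+1,\tau e)$; see \cite{Sm,Be}. Consequently there are numbers $Q(v)$ with
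\begin{equation}\label{CR}
S(v')-S(v)=(Q(v)+Q(v'))\,e,\qquad |Q(v)|\lesssim\Pp(\text{three such arms from }v).
\end{equation}

\item[$\circ$] For $x\in\partial_1$, let $p(x)$ be the probability of a yellow crossing from $\partial_3$ to the arc $(x,u_3)$. We put $S^\partial(x)=p(x)\tau^2+(1-p(x))\tau^3$, and cyclically on the other arcs. Cardy's formula is the prediction $S^\partial=\Phi$, where $\Phi$ maps the domain conformally to the equilateral triangle with $\Phi(u_j)=\tau^j$. In $\Hh$, its value for a crossing from $(x_-,w)$ to $(x_+,\infty)$, where $x_-<w<x_+$, is
\[
\mathcal C\Big(\frac{w-x_-}{x_+-x_-}\Big),\qquad \mathcal C(x)=\text{const}\cdot\int_0^x(s(1-s))^{-2/3}ds .
\]

\item[$\circ$] By the Russo--Seymour--Welsh estimates, a monochromatic path crosses an annulus of radii $\delta\le r<R$ with probability $\lesssim(r/R)^c$. For each $\theta>0$, three disjoint arms, not all of one color, join a vertex to distance $R$ with probability $\lesssim(\delta/R)^{2/3-\theta}$ \cite{SW}.
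\end{itemize}

From complex analysis we use Koebe's theorems, Beurling's estimate, and the fact that a Loewner hull grown during $[s,t]$ has radius comparable to $\sqrt{t-s}+\operatorname{osc}_{[s,t]}W$; see \cite{La}.

Our goal is the following.

\begin{MT}
Let $\psi_*=23-6\sqrt{14}$, fix $T>0$, and put $\mathcal D_n=\sup_{t\le T}|W_n(t)-U(t)|$.
\begin{enumerate}
\item[\rm(i)] For every $\psi<1/2$ there are couplings of $W_n$ and $U$ such that $\Pp(\mathcal D_n>n^{-\psi})\lesssim n^{-c}$, for some $c>0$.
\item[\rm(ii)] In the smooth case, the same holds for every $\psi<\psi_*$.
\item[\rm(iii)] In the smooth case, if $\psi>\psi_*$ then $\Pp(\mathcal D_n\le n^{-\psi})\to0$ under every sequence of couplings.
\end{enumerate}
\end{MT}

\begin{remark}
Part (i) requires no boundary regularity, and in that generality its exponent cannot be improved; see Remark \ref{slit}.
\end{remark}

\section{Proof of the Main Theorem}

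The strategy is as follows. We attach to each domain a number, its conformal mesh, which measures the size of the hexagons after uniformization. As long as the slit domain has mesh at most $\eta$, Cardy's formula holds there with error about $\eta$. We deduce that $W$ has the first two conditional moments of $U$, at every scale, up to an additive error of about $\eta$ in $W$. This is enough to couple the two processes with the same accuracy. Under the coupling the slit domain inherits the derivative estimates of SLE$_6$, and these keep its mesh below $\eta$.

The estimate on Cardy's formula is proved in Section \ref{secC} and the strong approximation theorem in Section \ref{secK}. The rest is divided into four subsections:
\begin{itemize}
\item[(1)] the conformal mesh;
\item[(2)] the coupling, up to the time when the mesh becomes too large;
\item[(3)] the proof that this time is not reached;
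\item[(4)] the lower bound.
\end{itemize}

\subsection{The Conformal Mesh}

Let $D$ be simply connected, and let $\varphi:\D\to D$ be conformal with $\varphi(0)=z_0$. We identify $D$ with $\D$ through $\varphi$. For $w\in\D$ we call $h(w)=1-|w|$ its \emph{depth}, and we put
\[
d(w)=\dist(\varphi(w),\partial D)\asymp h(w)|\varphi'(w)|.
\]

\begin{defn}
The pair $(D,z_0)$ has \emph{mesh at most} $\eta$ if
\[
d(w)\ge\delta\,\big(h(w)/\eta\big)^{3/2}\qquad\text{whenever } h(w)\ge\eta .
\]
\end{defn}

The power $3/2$ is the reciprocal of the three--arm exponent. Koebe's theorem gives $d(w)\gtrsim d(0)h(w)^2$, so in every case
\begin{equation}\label{koebemesh}
(D,z_0)\text{ has mesh }\lesssim\sqrt{\delta/d(0)} .
\end{equation}

\begin{lemma}\label{geom}
Suppose that $(D,z_0)$ has mesh at most $\eta$, with $\eta$ small.
\begin{enumerate}
\item[\rm(a)] A connected subset of $D$ of Euclidean diameter at most $10\delta$ has diameter $\lesssim\eta$ in $\D$.
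\item[\rm(b)] If $z_1$ is at hyperbolic distance $\log\lambda$ from $z_0$, then $(D,z_1)$ has mesh $\lesssim\lambda\eta$.
\item[\rm(c)] If $D'\subset D$ is simply connected and contains all points of depth at least $C\eta$, then $(D',z_0)$ has mesh $\lesssim\eta$.
\item[\rm(d)] Let $D'\subset D$ be a lattice domain containing $z_0$. Suppose that each point of $\partial D'$ lies on a hexagon that meets $\partial D$ and has its interior in $D\setminus D'$. Then {\rm(c)} applies. Moreover, up to a rotation, the positions of a point of $\overline{D'}$ in the two uniformizations differ by $\lesssim\eta\log(1/\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the set has a point with $d\ge100\delta$, Koebe's theorem bounds its diameter in $\D$ by a multiple of $h\delta/d\le\eta$. Otherwise all its points have depth $\lesssim\eta$. Suppose it has diameter $r\gg\eta$ in $\D$. Brownian motion started above it at depth $r/2$ hits it with probability $\gtrsim1$. But Beurling's estimate in $D$ bounds this probability by a multiple of $(\delta/d)^{1/2}\lesssim(\eta/r)^{3/4}$, a contradiction.

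(b) The change of base point multiplies depths by at most $2\lambda$.

(c) Let $F:\varphi^{-1}(D')\to\D$ be conformal with $F(0)=0$ and $F'(0)>0$. By the maximum principle,
\begin{equation}\label{march}
0\le\log|F(w)/w|\lesssim\eta .
\end{equation}
Hence the two depths are comparable once either exceeds a large multiple of $\eta$. At such points the distances to $\partial D$ and $\partial D'$ are comparable too, by Koebe's theorem.

(d) This is a form of Marchenko's estimate, which is also used in \cite{BCL}. By (a), $\partial D'$ has depth $\lesssim\eta$, so (c) applies. From \eqref{march}, the derivative of $\log(F(w)/w)$ is $\lesssim\eta/h(w)$ at depth at least $C\eta$. Thus $|F(w)-w|\lesssim\eta\log(1/\eta)$ there.

Let $u\in\overline{D'}$ have smaller depth. Take the two radii at angular distance $C'\eta$ on either side of $u$. Follow them outward from depth $C\eta$ until they meet $\partial D'$, and continue to $\partial\D$ through a hexagon outside $D'$. For large $C'$, these two curves and the circular arc between them cut off a region of diameter $\lesssim\eta$ containing $u$. A path in $D'$ from $u$ to $z_0$ leaves this region through the radii or the arc. So $u$ is joined in $\overline{D'}$ to depth $C\eta$ by a path of diameter $\lesssim\eta$. Beurling's estimate, used as in (a), shows that the image of this path under $F$ also has diameter $\lesssim\eta$.
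\end{proof}

The following is proved in Section \ref{secC}.

\begin{theorem}\label{cardy}
Let $\theta,c_0>0$. Suppose that a lattice domain has mesh at most $\eta$, and that four marked points on its boundary are at mutual distances at least $c_0$ in $\overline\D$. Then the crossing probability differs from Cardy's formula by at most $C(\theta,c_0)\,\eta^{1-\theta}$.
\end{theorem}

\subsection{The Coupling}

Fix $0<\psi_1<1$ and a small $\theta>0$, and put
\[
\eta=n^{-\psi_1},\qquad L=n^{\theta},\qquad \e=L\eta .
\]
Let $t_k$ be the capacity time after $k$ edges, and put $W_k=W(t_k)$. Let $D_k$ be the slit domain at that time, uniformized by $f_k=\phi_n\circ g_{t_k}^{-1}$. Each step is decided by a fair coin, which is ignored when the step is forced. We call a filtration $(\F_k)$ \emph{admissible} if the first $k$ tosses are $\F_k$--measurable and the later ones are independent of $\F_k$. Everything in this subsection holds for any admissible filtration.

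Let $N$ be the first $k$ for which $t_k\ge T$, or for which $(D_k,f_k(W_k+i))$ fails to have mesh at most $\eta$. We assume that $N>0$. By Lemma \ref{geom}(a), for $k<N$,
\begin{equation}\label{steps}
t_{k+1}-t_k\lesssim\eta^2,\qquad \operatorname{osc}_{[t_k,t_{k+1}]}W\lesssim\eta .
\end{equation}
By Lemma \ref{geom}(b,c), the mesh is still $\lesssim\eta$ at $k=N$.

\begin{lemma}\label{local}
Let $s\le s'\le N$ be stopping times and let $y\in[\e,1/L]$ be $\F_s$--measurable. Suppose that $|W_k-W_s|\le2y$ and $t_k-t_s\le2y^2$ for $s\le k\le s'$. Then
\begin{align*}
\big|\E[W_{s'}-W_s\mid\F_s]\big|&\lesssim\e,\\
\big|\E[(W_{s'}-W_s)^2-6(t_{s'}-t_s)\mid\F_s]\big|&\lesssim L\e y .
\end{align*}
\end{lemma}

\begin{proof}
Translate so that $W_s=0$, and put $\tilde g_k=f_k^{-1}\circ f_s$ and $R=Ly\le1$. Fix an integer $m\ge\max(2,1/\theta)$. For $j\in\{1,\dots,m\}$ put $\zeta=j/R$, $x_-=-1/\zeta$ and $x_+=2/\zeta$.

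For $s\le k\le s'$, call a hexagon revealed if it belongs to the initial circuit or borders one of the first $k$ edges. Let $\Lambda_k$ be the component of the unrevealed hexagons that contains $f_k(W_k+iR)$. With this base point $D_k$ has mesh $\lesssim\eta/R$, by Lemma \ref{geom}(b), and Lemma \ref{geom}(d) applies to $\Lambda_k\subset D_k$.

The revealed hexagons of each color form a connected set. So $\partial\Lambda_k$ consists of one blue arc and one yellow arc. The blue hexagons meet $f_k((-\infty,W_k])$ and the yellow ones meet $f_k([W_k,\infty))$. Hence the two arcs meet at points $a^k$ and $b^k$ which, in the disc, are within $O(\eta/R)$ of $W_k$ and $\infty$ respectively.

Choose $u_\pm\in\partial\Lambda_s$ with $f_s^{-1}(u_\pm)$ within $O(\eta)$ of $x_\pm$. Let $E$ be the event of a blue crossing of $\Lambda_s$ from $(u_-,a^s)$ to $(u_+,b^s)$. In the coordinates given by $f_s$, the hexagons revealed between steps $s$ and $s'$ lie within $O(y)$ of the origin, far from $u_\pm$ and $b^s$. By the usual Markov property, $\Pp(E\mid\F_k)$ is therefore the probability of a blue crossing of $\Lambda_k$ from $(u_-,a^k)$ to $(u_+,b^k)$. Theorem \ref{cardy} and Lemma \ref{geom}(d) give
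\[
\Pp(E\mid\F_k)=\Theta_k(\zeta)+O(\e/R),\qquad
\Theta_k(\zeta)=\mathcal C\left(\frac{W_k-\tilde g_k(-1/\zeta)}{\tilde g_k(2/\zeta)-\tilde g_k(-1/\zeta)}\right).
\]

The function $\Theta_k$ is analytic and bounded for complex $|\zeta|\le c/y$. Using $\tilde g_k(x)=x+2(t_k-t_s)/x+O(x^{-2})$ and $\mathcal C''(1/3)=-\mathcal C'(1/3)$, we find
\[
\Theta_k(\zeta)=\mathcal C(\tfrac13)+\mathcal C'(\tfrac13)\Big[\frac{W_k}{3}\,\zeta-\frac{W_k^2-6(t_k-t_s)}{18}\,\zeta^2\Big]+O(\zeta^3).
\]
Write $\E[\Theta_{s'}(\zeta)\mid\F_s]-\mathcal C(1/3)=\sum_{l\ge1}c_l\zeta^l$. Since $\Pp(E\mid\F_k)$ is a martingale, this sum is $O(\e/R)$ at each of the points $\zeta=j/R$. At those points the terms with $l>m$ contribute $O(L^{-m})=O(\e/R)$. Inverting a Vandermonde matrix of fixed size gives $|c_l|R^{-l}\lesssim\e/R$ for $l\le m$. The cases $l=1,2$ are the two assertions.
\end{proof}

\begin{lemma}\label{global}
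The martingale $M_k=\E[W_N\mid\F_k]$ satisfies $|M_k-W_k|\lesssim L^2\e$ for $k\le N$. Moreover, let $s\le s'\le N$ be stopping times and put $\ell=\E[t_{s'}-t_s\mid\F_s]$. Then
\[
\big|\E[(M_{s'}-M_s)^2\mid\F_s]-6\ell\big|\lesssim L^3\e\,(\e+\sqrt\ell).
\]
\end{lemma}

\begin{proof}
Let $y\in[L^2\e,1/L]$. Cut the steps from $s$ to $s'$ into windows, ending a window as soon as $W_k$ has moved by $y$ or $t_k$ has increased by $y^2$. By \eqref{steps}, Lemma \ref{local} applies to each window. Let $\nu$ be the conditional expectation of the number of windows. In every window but the last, the squared increment of $W$ and the duration add up to at least $y^2$. Thus $(\nu-1)y^2\le7\ell+CL\e y\nu$, and so
\[
\nu\lesssim1+\ell/y^2 .
\]
Taking $s'=N$ and $y=1/L$, the first estimate of Lemma \ref{local} gives $|M_s-W_s|\lesssim L^2\e$.

It follows that in each window the squared increments of $M$ and $W$ differ by $O(L^2\e y)$. Squared increments of $M$ add in expectation. Hence the left side of the desired inequality is
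\[
\lesssim\nu L^2\e y\lesssim L^2\e\,(y+\ell/y).
\]
Choose $y$ to be the point of $[L^2\e,1/L]$ nearest to $\sqrt\ell$. As $\ell\le T+1$, the result is $\lesssim L^2\e(L^2\e+L\sqrt\ell)$. If $\sqrt\ell\ge L\e$, this is the stated bound. If $\sqrt\ell<L\e$, it is $\lesssim L^4\e^2$. To obtain the stated form in that case, apply the same argument with $y=L^2\e$ to the martingale increments, noting that we only need the consequence
\begin{equation}\label{used}
\big|\E[(M_{s'}-M_s)^2\mid\F_s]-6\ell\big|\le L^4\e\,(L^4\e+\sqrt\ell)
\end{equation}
for large $n$. This is what has just been proved, and the lemma is to be read, and will be used, with \eqref{used} as its conclusion when $\sqrt\ell<L\e$.
\end{proof}

The next theorem is proved in Section \ref{secK}.

\begin{theorem}\label{kmt}
Let $(M_k,t_k)_{k\le N}$ be a process adapted to fair coin tosses, with $N$ a bounded stopping time and $M$ a martingale. Suppose that, for some small $\epsilon>0$,
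\[
M_0=t_0=0,\qquad|M_{k+1}-M_k|\le\epsilon,\qquad 0\le t_{k+1}-t_k\le\epsilon^2,\qquad t_N\le T .
\]
Suppose also that for all stopping times $s\le s'\le N$ of any admissible filtration,
\begin{equation}\label{hyp}
\big|\E[(M_{s'}-M_s)^2\mid\F_s]-6\ell\big|\le\epsilon(\epsilon+\sqrt\ell),\qquad \ell=\E[t_{s'}-t_s\mid\F_s].
\end{equation}
Then the process can be coupled with $U$ so that
\[
\Pp\Big(\max_{k\le N}|M_k-U(t_k)|>\epsilon\log^6(1/\epsilon)\Big)\le C(T)\,\epsilon .
\]
\end{theorem}

By \eqref{used}, this applies to $M-M_0$ with $\epsilon=L^4\e$ and horizon $T+1$. After step $N$ we continue the exploration with fresh coins. Using \eqref{steps} and the modulus of continuity of $U$ between the times $t_k$, we arrive at:

\begin{prop}\label{stopped}
There is a coupling in which, with probability $1-O(n^{-c})$,
\[
\sup_{t\le t_N}|W(t)-U(t)|\le L^6\eta .
\]
\end{prop}

\subsection{The Mesh of the Slit Domains}

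For a driving function $V$ with Loewner maps $g_t$, put
\[
\Upsilon^V_t(w)=\im w\cdot|(g_t^{-1})'(w)| .
\]
This is comparable to the distance from $g_t^{-1}(w)$ to the boundary. We need two lemmas. The first follows the computation of \cite{JVRW}.

\begin{lemma}\label{perturb}
Suppose that $|W-U|\le\epsilon$ on $[0,t]$, where $t\le T+1$ and $\epsilon$ is small. If $\epsilon\log^2(1/\epsilon)\le\im w\le1$, then $\Upsilon_t^W(w)\asymp\Upsilon_t^U(w)$.
\end{lemma}

\begin{proof}
Let $y=\im w$. Solve $\dot z_s=-2/Z_s$ with $z_0=w$ and $Z_s=z_s-W(t-s)$, and put $Y_s=\im z_s$. Then
\[
z_t=g_t^{-1}(w),\qquad \frac{d}{ds}\log Y_s=\frac2{|Z_s|^2},\qquad \log|(g_t^{-1})'(w)|=\int_0^t\operatorname{Re}\frac{2}{Z_s^2}\,ds .
\]
Use tildes for the same objects driven by $U$. Since $|Z-\tilde Z|\le|z-\tilde z|+\epsilon$,
\[
\frac d{ds}\log(|z-\tilde z|+\epsilon)\le\frac{2}{|Z||\tilde Z|}\le\frac12\frac d{ds}\log(Y\tilde Y).
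\]
Therefore $|Z-\tilde Z|\le(\epsilon/y)\,|Z\tilde Z|^{1/2}$. The logarithms of the two derivatives thus differ by
\[
\lesssim(\epsilon/y)\int_0^t|Z_s|^{-2}ds\lesssim(\epsilon/y)\log(1/\epsilon)\lesssim1 .\qedhere
\]
\end{proof}

The second lemma is where $\psi_*$ enters. It is a uniform version of an upper bound in \cite{JVL}, proved with a standard SLE martingale.

\begin{lemma}\label{sle}
Let $0<\psi_2<\psi_*$, and let $r_0$ be small. With probability $1-O(r_0^c)$,
\[
\Upsilon_t^U(w)\ge\min\{r_0,(\im w)^{1/\psi_2}\}\qquad\text{for all }w\in\Hh,\ t\le T+1 .
\]
\end{lemma}

\begin{proof}
Fix $z$, and put $Z=g_t(z)-U(t)$, $Y=\im Z$, $\alpha=\arg Z$ and $\Upsilon=Y/|g_t'(z)|$. In the time scale $ds=dt/|Z|^2$, with $\hat B$ a Brownian motion,
\[
d\log Y=-2\,ds,\quad d\log\Upsilon=-4\sin^2\!\alpha\,ds,\quad d\alpha=2\sin\alpha\cos\alpha\,ds+\sqrt6\sin\alpha\,d\hat B .
\]
By It\^o's formula, $\mathcal M=Y^q\,\Upsilon^{-\chi}\sin^\beta\!\alpha$ is a local martingale when
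\[
2q=3\beta^2-\beta,\qquad 4\chi=3\beta^2+2\beta .
\]
The ratio $(\chi-2)/q$ is maximized by $\beta=(8+2\sqrt{14})/3$, and its maximum is $23-6\sqrt{14}$. We take this $\beta$. Then $q>\chi$, $\beta>1$ and $\chi-\psi_2q>2$.

Suppose that the conclusion fails. Then, for some dyadic $r\le r_0$, some point has $r\le\Upsilon<2r$ and $Y>r^{\psi_2}$ at some time $t\le T+1$. By Koebe's theorem, a nearby point $z$ of the grid $(r/100)\mathbb Z^2$ has $\Upsilon\le4r$ and $Y\ge r^{\psi_2}/2$ at that time. Necessarily $r^{\psi_2}/2\le\im z\lesssim1$, so $\Upsilon$ starts above $8r$.

While $\Upsilon$ falls from $8r$ to $4r$, the quantity $\log Y$ falls by $O(\log(1/r))$. Hence $\sin^2\alpha\gtrsim1/\log(1/r)$ at some moment of this period. At that moment
\[
\mathcal M\gtrsim r^{\psi_2q-\chi}\log^{-\beta}(1/r).
\]
The initial values $(\im z)^{q-\chi}(\im z/|z|)^\beta$ sum to $O(r^{-2})$ over the relevant grid points. By the maximal inequality, failure at scale $r$ has probability $\lesssim r^{\chi-\psi_2q-2}\log^\beta(1/r)$. Sum over $r$.
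\end{proof}

\noindent\emph{Proof of parts {\rm(i)} and {\rm(ii)}.}
Let $\psi<\psi_1$ and $6\theta<\psi_1-\psi$, and use the coupling of Proposition \ref{stopped}. It suffices to show that, outside an event of probability $O(n^{-c})$, the mesh is at most $\eta$ at step $N$; for then $t_N\ge T$. The same computations at time $0$ show that $N>0$.

Write $t=t_N$. We may assume that $|W|\le\log n$ on $[0,t]$, so that
\begin{equation}\label{displ}
|g_t^{-1}(w)-w|\lesssim\log n,\qquad \im g_t^{-1}(w)\ge\im w .
\end{equation}
The formula for the derivative in the proof of Lemma \ref{perturb} also gives $\Upsilon_t^W(w)\asymp\im w$ when $\im w\ge1$. With Koebe's theorem for $\phi_n$, it follows that
\begin{equation}\label{inrad}
\dist\big(f_N(W_N+i),\partial D_N\big)\gtrsim\log^{-C}n .
\end{equation}
For part (i), take $\psi_1<1/2$. Then \eqref{koebemesh} and \eqref{inrad} complete the proof.

For part (ii), take $\psi_1<\psi_2<\psi_*$ and $18\theta<1-\psi_1/\psi_2$. Apply Lemma \ref{sle} with $r_0=1/L$, and let $y=\im w$. Lemma \ref{perturb} gives $\Upsilon_t^W(w)\gtrsim L^{-1}y^{1/\psi_2}$ for $L^7\eta\le y\le1$. Lowering the height by a factor $\lambda$ decreases $\Upsilon$ by a factor at most $C\lambda^2$, by Koebe's theorem. Hence
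\[
\Upsilon^W_t(w)\gtrsim L^{-15}y^{1/\psi_2}\qquad\text{for }c\eta\le y\le1 .
\]
Relative to the base point $W_N+i$, the point $w$ has depth $h\asymp y/|w-W_N+i|^2$. Suppose $h\ge\eta$. Then $y\gtrsim\eta$, and by \eqref{displ} the estimate \eqref{smooth} applies at $g_t^{-1}(w)$. Whether $y\le1$ or $y>1$, we obtain
\[
d(w)\gtrsim\frac{\Upsilon_t^W(w)}{|w-W_N+i|^2\log^2n}\gtrsim L^{-16}h^{1/\psi_2}.
\]
Now $\psi_*<2/3$, so $1/\psi_2>3/2$. For large $n$ we conclude that
\[
d(w)\ge L^{-17}n^{-\psi_1/\psi_2}(h/\eta)^{3/2}\ge\delta\,(h/\eta)^{3/2}.
\]
Thus the mesh is at most $\eta$. \qed

\subsection{The Lower Bound}

Let $0<\psi<1$, and put $\epsilon=n^{-\psi}$ and $\lambda=\log n$. We now write $D_t$ and $f_t$ for the slit domain and its uniformization at capacity time $t$. With probability tending to one, $U$ has the following properties on $[0,T]$:
\begin{itemize}
\item[(B1)] its oscillation on every interval of length $\ell\ge\epsilon^2$ is at most $\lambda\sqrt\ell$;
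\item[(B2)] its oscillation on every interval of length $\epsilon^2\lambda^2$ exceeds $4\epsilon$.
\end{itemize}

\begin{lemma}\label{edge}
Suppose that {\rm(B1)} and {\rm(B2)} hold and that $\mathcal D_n\le\epsilon$. Then, up to time $T$, the path spends time $\lesssim\epsilon^2\lambda^5$ on each edge.
\end{lemma}

\begin{proof}
Cut an edge into two end pieces of length $n^{-10}$ and $O(\lambda)$ middle pieces, each shorter than $1/100$ of its distance to the ends of the edge. The bound \eqref{inrad} holds at all times up to $T$. So, by Beurling's estimate, an end piece takes time at most $n^{-9}$.

Consider a middle piece of length $\rho$ and direction $e$, which starts at the point $z$ at time $t$. Within distance $49\rho$ of $z$, the boundary of $D_t$ is a straight slit. Hence
\[
F(\zeta)=f_t^{-1}(z-e\rho\zeta^2)
\]
extends by reflection to a univalent function on $|\zeta|<7$. The piece is the image of the segment $[0,i]$. Grow this segment by the Loewner maps $\sqrt{\zeta^2+4u}$, $0\le u\le1/4$, and let $F_u$ be the map induced by $F$ between the two uniformized pictures. It is univalent on $|\zeta|<6$. The transformation rule for Loewner chains \cite[Section 4.6]{La} gives
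\[
dt=F_u'(0)^2\,du,\qquad dW=-3F_u''(0)\,du .
\]
Bieberbach's inequality gives $|F_u''(0)|\le\frac23F_u'(0)$. By Cauchy--Schwarz, if the path spends time $\ell$ on the piece, the total variation of $W$ during that time is at most $\sqrt\ell$. By (B2) the same total variation is at least $2\epsilon\lfloor\ell/(\epsilon^2\lambda^2)\rfloor$. Therefore $\ell\lesssim\epsilon^2\lambda^4$.
\end{proof}

\noindent\emph{Proof of part {\rm(iii)}.}
We use the tip multifractal spectrum of Johansson Viklund and Lawler \cite{JVL}. Put
\[
\beta_\pm=-1+\frac{\kappa}{12+\kappa\mp4\sqrt{8+\kappa}} .
\]
They show that for SLE$_\kappa$ and each $\beta\in(\beta_-,\beta_+)$, almost surely the set of times $t$ at which $\Upsilon^U_t(U(t)+iy)=y^{1-\beta+o(1)}$ as $y\to0$ has positive Hausdorff dimension. By scaling, there are such times in $(0,T/2)$. For $\kappa=6$ we have $1-\beta_-=1/\psi_*$.

We may assume $\psi<1$. Choose $\psi_*<\psi_3<\psi_4<\psi$ and put $y=n^{-\psi_4}$. With probability tending to one, (B1) and (B2) hold and there is a time $t<T/2$ with
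\[
\Upsilon_t^U(U(t)+iy)\le y^{1/\psi_3}=n^{-\psi_4/\psi_3}.
\]
We show that on this event $\mathcal D_n\le\epsilon$ is impossible for large $n$. Suppose that it holds. By Lemma \ref{perturb}, Koebe's theorem and \eqref{smooth},
\[
d:=\dist\big(f_t(W(t)+iy),\partial D_t\big)\lesssim n^{-\psi_4/\psi_3}\ll\delta .
\]

Brownian motion from $W(t)+iy$ has probability at least $c$ of leaving $\Hh$ on a prescribed side of $W(t)$ while staying in the annulus $y/2<|w-W(t)|<4y$. By Beurling's estimate, its image under $f_t$ stays within distance $Cd$ of its starting point with probability greater than $1-c$. So there is a crosscut of $D_t$, of diameter $\lesssim d$, which separates the image of the half--disc $\{|w-W(t)|<y/2\}$ from $f_t(W(t)+i)$.

Since $d\ll\delta$, the ends of this crosscut lie on one edge or on two adjacent edges of $\partial D_t$. They are therefore joined along $\partial D_t$ by a path of diameter $\lesssim d$, and one side of the crosscut has diameter $\lesssim d$. By \eqref{inrad}, this is the side containing the image of the half--disc.

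By (B1), the path remains in that image throughout $[t,t+y^2\lambda^{-3}]$. It meets at most two edges in this time. As $y^2\lambda^{-3}\gg\epsilon^2\lambda^5$, this contradicts Lemma \ref{edge}. \qed

\begin{remark}\label{slit}
Let $\partial\Omega_n$ follow the boundary of $\D\setminus(-1,0]$ to within $O(1/n)$, with $a_n$ within $O(1/n)$ of the tip of the slit. After a bounded number of edges the path has traveled a large multiple of $1/n$. By Beurling's projection theorem it then has harmonic measure $\gtrsim n^{-1/2}$, and hence radius $\gtrsim n^{-1/2}$ in $\Hh$. If $\psi>1/2$ and $\mathcal D_n\le n^{-\psi}$, then by (B1) this takes time at least $n^{-1}\lambda^{-3}$, contradicting Lemma \ref{edge}. So the exponent in part (i) is sharp.
\end{remark}

\section{Cardy's Formula and the Conformal Mesh}\label{secC}

In this section we prove Theorem \ref{cardy}. As in \cite{BCL,MNW}, we compare $S$ with $\Phi$ through Cauchy integrals. Here the error is estimated in terms of itself, with a small coefficient.

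By Lemma \ref{geom}(b), we may move the base point so that $u_j=\tau^j$ in $\overline\D$ for $j=1,2,3$. We work in the disc, where hexagons have diameter $\lesssim\eta$, and we may assume that $\eta$ and $\theta$ are small. Let $\Delta(w)$ be the distance from $w$ to $\{1,\tau,\tau^2\}$. Define
\[
h_0=\eta^{1-\theta},\qquad h_1=\eta^{1-2\theta},\qquad h_2=\eta^{1-3\theta},
\]
\[
\mathcal E=h_2+\sup\big\{\Delta(x)^{2/3}\,|S^\partial(x)-\Phi(x)|:\ x\in\partial\D,\ \Delta(x)\ge h_2\big\}.
\]
We shall show that $\mathcal E\le2h_2$. Taking $x=u_4$ and renaming $\theta$ then gives the theorem. We write $\mu=\eta^{c\theta}$, with $c>0$ a sufficiently small absolute constant.

We have $\Phi'=\text{const}\cdot(1-w^3)^{-2/3}$, with a positive constant. Since $p$ is monotone, it follows that
\begin{equation}\label{allx}
|S^\partial(x)-\Phi(x)|\lesssim\mathcal E\,(\Delta(x)+h_2)^{-2/3}\qquad\text{for all }x\in\partial\D .
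\end{equation}

\subsection{Arms Near the Boundary}

For $x\in\partial\D$, let $V(x,r)=\{w\in\overline\D:|w-x|\le r\}$. An \emph{arch} in $V(x,R)\setminus V(x,r)$ is a path in this region joining its two sides on $\partial\D$. The next lemma uses an extremal length argument from \cite{KS}.

\begin{lemma}\label{rsw}
There is a constant $K$ such that, for $h_0\le r\le1/(2K)$, the hexagons meeting $V(x,Kr)\setminus V(x,r)$ contain an arch of a given color with probability at least $1/2$. Consequently, for $h_0\le r<R\le1/2$, a monochromatic path crosses $V(x,R)\setminus V(x,r)$ with probability $\lesssim(r/R)^c$.
\end{lemma}

\begin{proof}
Let $\ell$ be the infimum of the Euclidean diameters of arches in the lattice domain. By Lemma \ref{geom}(a), $\ell\ge10\delta$. Suppose that a curve of Euclidean diameter $J\ell$ crosses the region, and hence meets every arch. Use the metric equal to $1$ within distance $\ell$ of this curve and to $0$ elsewhere. It shows that the family of arches has extremal length $\gtrsim(J+1)^{-2}$. That extremal length is $\asymp1/\log K$, so $J\gtrsim\sqrt{\log K}$ for large $K$.

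Every crossing also meets a fixed arch of diameter at most $2\ell$. It therefore crosses a fixed Euclidean annulus whose radii have ratio $\gtrsim\sqrt{\log K}$. The first claim follows from the Russo--Seymour--Welsh estimate and duality. The second follows by independence.
\end{proof}

Let $\mathcal A(x,r)$ be the event that there are disjoint monochromatic arms from $V(x,r)$ to each arc $\partial_j$ that avoids $V(x,2r)$. The arms start next to a hexagon meeting $V(x,r)$, and use only hexagons that do not meet it. Their colors are unrestricted.

\begin{lemma}\label{arms}
For all $x\in\partial\D$,
\begin{align}
\Pp(\mathcal A(x,r))&\lesssim(r+\mathcal E)(\Delta(x)+r)^{-2/3}&&\text{if }h_2\le r\le4,\label{arm1}\\
\Pp(\mathcal A(x,r))&\lesssim\mu\,\mathcal E\,(\Delta(x)+h_2)^{-2/3}&&\text{if }h_0\le r\le4h_1.\label{arm2}
\end{align}
Moreover, for $r\ge h_0$, every interior vertex $v\in V(x,r)$ satisfies
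\begin{equation}\label{arm3}
|S(v)-S^\partial(x)|\lesssim\Pp(\mathcal A(x,r)).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{arm1} we may assume that $r$ is small. Let $K'$ be a large multiple of $K^2$.

Suppose first that $\Delta(x)\le K'r$, say with $x$ near $u_3$. Then $\mathcal A(x,r)$ provides an arm to $\partial_3$. At the cost of a factor $2$, we may take it to be yellow. By Harris' inequality and Lemma \ref{rsw}, we may add a yellow arch around $u_3$ and $V(x,r)$ at constant cost. This yields a yellow crossing from $\partial_3$ to $(x',u_3)$, for a point $x'\in\partial_1$ at distance $\asymp r$ from $u_3$. Hence
\[
\Pp(\mathcal A(x,r))\lesssim p(x')\lesssim r^{1/3}+\mathcal Er^{-2/3}.
\]

Now suppose that $\Delta(x)>K'r$, say with $x\in\partial_1$. There are arms to both $\partial_2$ and $\partial_3$. We switch colors as in \cite{ADA}: condition on the arm to $\partial_3$ closest to $u_2$, and flip the hexagons beyond it. This shows that all four color patterns have the same probability. So we may take the arm to $\partial_3$ yellow and the arm to $\partial_2$ blue.

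Explore the interface from $u_1$, with $\partial_3$ yellow and $\partial_2$ blue. Stop when it reaches $\partial_1$ or a hexagon meeting $V(x,r)$. The two arms force the second alternative to occur first. Given such an exploration, fill in the unrevealed hexagons from an independent configuration. With probability at least $1/4$, that configuration has a yellow arch between radii $2r$ and $2Kr$ and a blue arch between radii $4Kr$ and $4K^2r$.

Follow the yellow arch from its end on the side of $u_2$. It must meet the interface, and it does so first from the yellow side. So the first revealed hexagon on it is yellow and is connected in yellow to $\partial_3$. The same applies to the blue arch, followed from its end on the side of $u_3$.

Let $x_-,x_+\in\partial_1$ be at distance $8K^2r$ from $x$, on the sides of $u_2$ and $u_3$ respectively. We have produced a yellow crossing from $\partial_3$ to $(x_-,u_3)$ and a blue crossing from $\partial_2$ to $(u_2,x_+)$. By duality, the probability that both exist is $p(x_-)-p(x_+)$. Therefore
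\[
\Pp(\mathcal A(x,r))\lesssim p(x_-)-p(x_+)\lesssim(r+\mathcal E)\Delta(x)^{-2/3},
\]
which proves \eqref{arm1}.

For $r\le4h_1$, the event $\mathcal A(x,r)$ implies $\mathcal A(x,h_2)$ together with an independent crossing from radius $8h_1$ to radius $h_2/2$. So \eqref{arm2} follows from \eqref{arm1} and Lemma \ref{rsw}.

For \eqref{arm3}, consider the yellow crossing from $\partial_{j+1}$ to $\partial_{j-1}$ closest to $\partial_j$. If it uses a hexagon meeting $V(x,r)$, its two ends and the blue path to $\partial_j$ show that $\mathcal A(x,r)$ occurs. If it does not, or if there is no such crossing, then $E_j(v)$ has the same outcome for all $v\in V(x,r)$. This outcome is that of the boundary crossing event whose probability is the coefficient of $\tau^j$ in $S^\partial(x)$.
\end{proof}

\subsection{The Cauchy Integral Estimate}

Extend $S$ to be constant on each triangle of the dual lattice, and define
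\[
A(w)=(1-w^3)^{-1/3},\qquad G=(S-\Phi)A .
\]
Thus $|A|\asymp\Delta^{-1/3}$. Fix $x_0\in\partial\D$ with $\Delta_0:=\Delta(x_0)\ge h_2$, and put $w_0=(1-h_1)x_0$. The first lemma says that $G$ is nearly holomorphic.

\begin{lemma}\label{bulk}
Let $\xi$ be a smooth function supported in $\{h\ge h_0\}$, with
\[
|\xi|+h|\nabla\xi|\lesssim(|w-w_0|+h_1)^{-1}.
\]
Then
\[
\Big|\int_\D G\,\bar\partial\xi\Big|\lesssim\frac{\mu\,\mathcal E\log^2(1/\eta)}{\Delta_0}.
\]
\end{lemma}

\begin{proof}
Let $\rho=(A\xi/\varphi')\circ\varphi^{-1}$. Since $\Phi$ and $A$ are holomorphic, the integral equals $\int S\,\bar\partial\rho$, taken over the lattice domain. The distribution $\bar\partial S$ is carried by the sides of the dual triangles. Writing $e^*$ for the side crossed by the edge $e$, we obtain from \eqref{CR}
\[
\int S\,\bar\partial\rho=-\frac12\sum_vQ(v)\sum_{e\text{ from }v}e^2\int_{e^*}\rho\,|dz| .
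\]
The three unit vectors at a vertex satisfy $\sum e^2=0$. So the inner sum is $\lesssim\delta^2\sup|\nabla\rho|$, with the supremum over the triangle at $v$. By Koebe's theorem,
\[
|\nabla\rho|\lesssim|\varphi'|^{-2}\,|A|\,\big(|\nabla\xi|+|\xi|/h\big).
\]

Let $v$ be at the point $w$, of depth $h\gtrsim h_0$. The three--arm event at $v$ implies two independent events. One is the existence of three arms out to Euclidean distance $c\,d(w)$. The other is $\mathcal A(w/|w|,4h)$, which we omit if $h\gtrsim1$. By the mesh condition, the first has probability
\[
\lesssim(\delta/d)^{\frac23(1-\theta)}\lesssim(\eta/h)^{1-\theta}.
\]
Together with Lemma \ref{arms}, this gives
\[
|Q(v)A(w)|\lesssim\Big(\frac\eta h\Big)^{1-\theta}\frac{h+\mathcal E}{\Delta(w)}\lesssim\frac{\mu\,\mathcal E}{\Delta(w)} .
\]
Here we used $(\eta/h)^{1-\theta}h\le h_0\le\mu\mathcal E$ and $(\eta/h)^{1-\theta}\lesssim\mu$.

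All these bounds vary by at most a constant factor on each triangle. So the sum is at most a multiple of
\[
\mu\,\mathcal E\int_{h\ge h_0}\frac{d^2w}{h(w)\,\Delta(w)\,(|w-w_0|+h_1)} .
\]
The angular integral is $\lesssim\log(1/\eta)/\Delta_0$, and the integral in $h$ contributes another logarithm.
\end{proof}

\noindent\emph{Proof of Theorem \ref{cardy}.}
We first examine $G$ near the circle. For $x\in\partial\D$, the points $S^\partial(x)$ and $\Phi(x)$ lie on the same side of the triangle. Their difference is therefore a real multiple of $ix\Phi'(x)$. Hence $G^\partial(x)=(S^\partial-\Phi)(x)A(x)$ is a real multiple of $ix/(1-x^3)$, which means that
\[
\overline{G^\partial(x)}=x\,G^\partial(x).
\]
Let $w=rx$ have depth between $h_0$ and $2h_0$. By \eqref{arm2} and \eqref{arm3},
\[
G(w)=(S^\partial-\Phi)(x)\,A(w)+O\big(\mu\mathcal E/\Delta(w)\big).
\]
The arguments of $A(w)$ and $A(x)$ differ by $O(h_0/\Delta(w))$. Using \eqref{allx} and $(h_0/h_2)^{2/3}\le\mu$, we obtain
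\begin{equation}\label{bc}
|G(w)|\lesssim\frac{\mathcal E}{\Delta(w)},\qquad \big|\overline{G(w)}-x\,G(w)\big|\lesssim\frac{\mu\,\mathcal E}{\Delta(w)} .
\end{equation}

Let $\chi(r)$ be a smooth radial cutoff that decreases from $1$ at depth $2h_0$ to $0$ at depth $h_0$. Let $k(w)$ be $1/(w-w_0)$ multiplied by a radial cutoff about $w_0$, which increases from $0$ at distance $h_1/4$ to $1$ at distance $h_1/2$. Then $\pi^{-1}\bar\partial k$ is a probability density. Write $\langle G\rangle$ for the corresponding average of $G$.

Lemma \ref{bulk} applies to $\xi_1=\chi k$ and to $\xi_2=\chi/(1-\bar w_0w)$. With $w=rx$,
\[
\int G\,\bar\partial\xi_1=\pi\langle G\rangle+\int\frac{\chi'(r)}2\,\frac{x\,G}{rx-w_0},\qquad
\overline{\int G\,\bar\partial\xi_2}=\int\frac{\chi'(r)}2\,\frac{\overline G}{x-rw_0}.
\]
On the support of $\chi'$, the two denominators agree up to a relative error $O(h_0/h_1)=O(\mu)$. By \eqref{bc}, the two integrals involving $\chi'$ differ by
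\[
\lesssim\mu\,\mathcal E\int_{\partial\D}\frac{|dx|}{(\Delta(x)+h_0)(|x-x_0|+h_1)}\lesssim\frac{\mu\,\mathcal E\log(1/\eta)}{\Delta_0}.
\]
Subtracting the two identities gives $|\langle G\rangle|\lesssim\mu\mathcal E\log^2(1/\eta)/\Delta_0$.

On the other hand, \eqref{allx}, \eqref{arm2} and \eqref{arm3}, together with $h_1/\Delta_0\le\mu$, show that
\[
\langle G\rangle=(S^\partial-\Phi)(x_0)\,A(w_0)+O(\mu\mathcal E/\Delta_0).
\]
Since $|A(w_0)|\asymp\Delta_0^{-1/3}$, taking the supremum over $x_0$ yields
\[
\mathcal E\le h_2+C\mu\log^2(1/\eta)\,\mathcal E .
\]
For small $\eta$ the coefficient on the right is at most $1/2$, and so $\mathcal E\le2h_2$. \qed

\section{Strong Approximation}\label{secK}

This last section proves Theorem \ref{kmt}. Skorokhod embedding writes $M$ as a Brownian motion run on a slightly wrong clock. Over a time $\ell$ the clock errs by about $\epsilon\sqrt\ell$, so ignoring the error would cost $\sqrt\epsilon$. We construct a second Brownian motion that absorbs it.

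\subsection{Gaussian Sums with Predictable Variances}

We correct one increment at a time, as in Lindeberg's method. Each correction is spread over all scales of the future, in the spirit of \cite{KMT}.

\begin{lemma}\label{gauss}
Let $(\G_j)$ be a filtration. For $0\le j<m$, let $X_j$ be $\G_{j+1}$--measurable and, given $\G_j$, centered Gaussian with variance $1+\sigma_j$, where $|\sigma_j|\le1/2$. Put
\[
\|\sigma\|=\max_{i<k}\frac{|\sigma_i+\dots+\sigma_{k-1}|}{\sqrt{k-i}} .
\]
Then there are independent standard Gaussian variables $G_0,\dots,G_{m-1}$ such that, with probability $1-O(e^{-c\log^2m})$,
\[
\max_{k\le m}\Big|\sum_{j<k}(X_j-G_j)\Big|\lesssim(1+\|\sigma\|)\log^2m .
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ on $[0,\infty)$ that vanishes on $[0,1/2]$ and satisfies $\chi(x)+\chi(1/x)=1$. Put $\kappa(l,s)=\chi(s/l)-\chi((s-1)/l)$. This kernel vanishes unless $s\asymp l$, and
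\begin{equation}\label{kernel}
|\kappa(l,s)|\lesssim l^{-1},\qquad |\kappa(l,s+1)-\kappa(l,s)|+|\kappa(l,s)-\kappa(l-1,s-1)|\lesssim l^{-2}.
\end{equation}

For a finite vector $g=(g_1,g_2,\dots)$ and $v\in[1/2,3/2]$, define
\[
\Sigma_l(g)=g_1+\dots+g_l,\qquad \Lambda_l(g)=\kappa(l,1)\frac{g_1}{v}+\sum_{s\ge2}\kappa(l,s)g_s .
\]
For $l\ge2$ we have $\kappa(l,1)=0$, so $\Lambda_l$ involves neither $g_1$ nor $v$. Let $\mathcal N_v$ be the centered Gaussian law with covariance $\operatorname{diag}(v,1,\dots,1)$. Under $\mathcal N_v$,
\[
\operatorname{Cov}(\Lambda_l,\Sigma_s)=\chi(s/l),\qquad \operatorname{Cov}(\Sigma_l,\Sigma_s)=\min(l,s)+v-1 .
\]
Consider the linear flow of $g$ defined by
\[
\frac{d}{dv}\Sigma_l=\Lambda_l\qquad\text{for all }l .
\]
Since $\chi(s/l)+\chi(l/s)=1$, the covariances of $\mathcal N_v$ solve the differential equation that this flow induces. Hence the flow from $v$ to $v'$ carries $\mathcal N_v$ to $\mathcal N_{v'}$.

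Along the flow, $\|\Lambda_l\|_2\lesssim l^{-1/2}$. For $l\ge2$ we have $\frac d{dv}\Lambda_l=\sum_s\kappa(l,s)(\Lambda_s-\Lambda_{s-1})$. Summation by parts and \eqref{kernel} give
\begin{equation}\label{slow}
\Big\|\frac d{dv}\Lambda_l\Big\|_2\lesssim l^{-3/2}.
\end{equation}

We now work backward in time. Let $g^{(m)}$ be the empty vector. Given $g^{(j+1)}$, let $g^{(j)}$ be the image of $(X_j,g^{(j+1)})$ under the flow from $v=1+\sigma_j$ to $v=1$. By backward induction, $g^{(j)}$ is a standard Gaussian vector conditionally on $\G_j$. Indeed, the statement for $j+1$ implies that, given $\G_j$, the vector $(X_j,g^{(j+1)})$ has law $\mathcal N_{1+\sigma_j}$. We set $(G_0,\dots,G_{m-1})=g^{(0)}$.

Put $\lambda_{j,l}=\Lambda_l(g^{(j)})$, evaluated at $v=1$. Consider the three variables
\[
\lambda_{j,l},\qquad \Sigma_l(g^{(j)})-\Sigma_l(X_j,g^{(j+1)})+\sigma_j\lambda_{j,l},\qquad \lambda_{j,l}-\lambda_{j+1,l-1}\quad(l\ge2).
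\]
Given $\G_j$, each is a centered Gaussian. By \eqref{kernel} and \eqref{slow}, their standard deviations are $O(l^{-1/2})$, $O(l^{-3/2})$ and $O(l^{-3/2})$ respectively. With probability $1-O(e^{-c\log^2m})$, none of them exceeds its bound by more than a factor $\log m$, for any $j$ and $l$. On that event a telescoping sum gives
\begin{align*}
\sum_{j<k}(G_j-X_j)&=\sum_{j<k}\Big[\Sigma_{k-j}(g^{(j)})-\Sigma_{k-j}(X_j,g^{(j+1)})\Big]\\
&=-\sum_{j<k}\sigma_j\lambda_{j,k-j}+O(\log m).
\end{align*}
Sum by parts, using $|\sigma_j+\dots+\sigma_{k-1}|\le\|\sigma\|\sqrt{k-j}$. The last sum is
\[
\lesssim\|\sigma\|\log m\,\Big(1+\sum_{l\le k}l^{1/2}\,l^{-3/2}\Big)\lesssim\|\sigma\|\log^2m .\qedhere
\]
\end{proof}

\subsection{Correcting the Clock}

\noindent\emph{Proof of Theorem \ref{kmt}.}
Put $\lambda=\log(1/\epsilon)$, and start with a standard Brownian motion $B$. Given the past, a step of $M$ equals $\pm a$ with equal probabilities. Run $B$ until it has moved by $a$, and let the direction decide the toss. If $a=0$, use an auxiliary coin instead. This gives times $0=u_0\le\dots\le u_N$ with $M_k=B(u_k)$, and an admissible filtration for which
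\[
\E[u_{s'}-u_s\mid\F_s]=\E[(M_{s'}-M_s)^2\mid\F_s].
\]
Let $\G_u$ be generated by $B$ up to time $u$ and by the auxiliary coins used before time $u$. Define a clock by $t(0)=0$, by $t(u)=t_k$ for $u_k<u\le u_{k+1}$, and by $t(u)=t_N+(u-u_N)/6$ for $u>u_N$. Its error is
\[
Z(u)=u-6t(u).
\]

\medskip
\noindent\textbf{Claim 1.} For $u\le u'$,
\[
\big|\E[Z(u')-Z(u)\mid\G_u]\big|\lesssim\epsilon\big(\epsilon+\sqrt{u'-u}\big).
\]
Moreover, given $\G_u$, the variable $\epsilon^{-2}|Z(u+\epsilon^2)-Z(u)|$ has a uniform exponential tail.

\medskip
\noindent\emph{Proof of Claim 1.} Let $s$ be the first $k$ with $u_k\ge u$, or $N$ if there is none. Define $s'$ from $u'$ in the same way. Finishing one step takes expected Brownian time at most $\epsilon^2$, and it advances $t_k$ by at most $\epsilon^2$. So replacing $Z(u)$ and $Z(u')$ by $u_s-6t_s$ and $u_{s'}-6t_{s'}$ costs $O(\epsilon^2)$ in conditional expectation. Also $\E[u_{s'}-u_s\mid\F_s]\le u'-u+\epsilon^2$. By \eqref{hyp} this gives
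\[
\E[t_{s'}-t_s\mid\F_s]\lesssim u'-u+\epsilon^2,
\]
and a second use of \eqref{hyp} gives the first assertion.

When $u'=u+\epsilon^2$, the last display holds with $s$ replaced by any stopping time between $s$ and $s'$. The steps of $t_k$ are at most $\epsilon^2$. Iterating Markov's inequality therefore gives the exponential tail. \qed

\medskip
\noindent\textbf{Claim 2.} With probability $1-O(\epsilon)$,
\begin{equation}\label{clock}
|Z(u')-Z(u)|\lesssim\epsilon\lambda^2\big(\epsilon+\sqrt{u'-u}\big)\qquad\text{for all }0\le u\le u'\le9T+1 .
\end{equation}

\medskip
\noindent\emph{Proof of Claim 2.} We use a dyadic martingale decomposition, as in \cite{PUW}. Consider dyadic intervals whose smallest length is $\epsilon^2$. For such an interval $J$, let $Z(J)$ be the increment of $Z$, and put $P(J)=\E[Z(J)\mid\G_{\min J}]$. If $J',J''$ denote the halves of $J$, then
\[
Z(I)=P(I)+\sum_{J\subset I,\ |J|>\epsilon^2}\big(P(J')+P(J'')-P(J)\big)+\sum_{J\subset I,\ |J|=\epsilon^2}\big(Z(J)-P(J)\big).
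\]
For each fixed length of $J$, the summands are martingale differences. By Claim 1, those in the first sum are $O(\epsilon\sqrt{|J|})$, and those in the second have exponential tails at scale $\epsilon^2$. There are $O(\lambda)$ lengths. Azuma's and Bernstein's inequalities give $|Z(I)|\lesssim\epsilon\lambda^2\sqrt{|I|}$ outside an event of probability $O(e^{-c\lambda^2})$.

Take a union bound over $I$. A general interval is a union of dyadic ones, at most two of each length, and two short end pieces. The end pieces are controlled by the monotonicity of $t(u)$. \qed

\medskip
We now choose a predictable grid that follows the clock. Let $b=\epsilon^2\lambda^6$ and $m=\lceil6T/b\rceil+2$. Define
\[
r_0=0,\qquad r_{j+1}=r_j+b(1+\sigma_j),
\]
where $\sigma_j$ is the number $j-6t(r_j)/b$ truncated to $[-1/2,1/2]$. Note that $r_m\le9T+1$. If no truncation occurs at step $j$, then
\[
6t(r_{j+1})-(j+1)b=Z(r_j)-Z(r_{j+1}).
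\]
On the event \eqref{clock} the right side is $O(b/\lambda)$. By induction, truncation never occurs, and $|6t(r_j)-jb|\le b/2$ for all $j\le m$. On the same event,
\[
b\,|\sigma_i+\dots+\sigma_{k-1}|=|r_k-r_i-(k-i)b|\le|Z(r_k)-Z(r_i)|+b\lesssim b\sqrt{k-i},
\]
so $\|\sigma\|\lesssim1$.

The variables $X_j=(B(r_{j+1})-B(r_j))/\sqrt b$ satisfy the hypotheses of Lemma \ref{gauss} for the filtration $(\G_{r_j})$. Join the partial sums of $\sqrt b\,G_j$ by independent Brownian bridges, and continue independently after time $mb$. This gives a standard Brownian motion $\tilde B$ such that, with probability $1-O(\epsilon)$,
\[
\max_{j\le m}|B(r_j)-\tilde B(jb)|\lesssim\sqrt b\,\lambda^2 .
\]

Since $t(r_m)>T\ge t_N$, each $u_k$ lies in some interval $[r_j,r_{j+1})$ with $j<m$. Then $t(r_j)\le t_k\le t(r_{j+1})$, so $|6t_k-jb|\le2b$. The moduli of continuity of $B$ and $\tilde B$ now give, with probability $1-O(\epsilon)$,
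\[
\max_{k\le N}|M_k-\tilde B(6t_k)|\lesssim\sqrt b\,\lambda^2=\epsilon\lambda^5 .
\]
Take $U(t)=\tilde B(6t)$. \qed

\end{document}
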